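\documentclass[leqno,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newenvironment{proof}{\noindent{\it Proof.}}{\hfill$\Box$\medskip}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}{\operatorname{abs}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\title{ALMOST LINEAR COMPLEXITY OF A BLACK-BOX SOLVER FOR FINITE ELEMENT DISCRETIZATIONS OF GENERAL LINEAR ELLIPTIC SYSTEMS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A single randomized algorithm is shown to solve the finite element equations of linear elliptic systems in $n^{1+o(1)}$ operations, provided that the condition number is polynomial in the number $n$ of unknowns. The algorithm accesses the matrix only through products with it and its transpose. It receives no mesh, coordinates, element matrices or near-null vectors. The problem may have any order, any space dimension and bounded measurable coefficients. It may be non-symmetric and indefinite, and the shape-regular mesh may be unstructured and graded. The analysis rests on a new sufficient condition for fast solvability: the entrywise absolute values of the normalized resolvents have small spectral norm. Such resolvents can be compressed from few matrix-vector products, and a discrete Caccioppoli inequality verifies the condition for finite element matrices.
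\end{abstract}

\section{Introduction}
Let $\Omega\subset\R^d$ be a bounded polyhedral domain. The Dirichlet problem for a linear elliptic system of order $2m$ asks for $u\in H^m_0(\Omega;\R^M)$ with
\begin{equation}\label{pde}
a(u,v):=\sum_{|\alpha|,|\beta|\le m}\int_\Omega \mathbf A_{\alpha\beta}D^\beta u\cdot D^\alpha v\,dx=(f,v)\qquad\text{for all } v\in H^m_0(\Omega;\R^M).
\end{equation}
The coefficients are bounded and measurable, and $a$ satisfies a G{\aa}rding inequality. Neither symmetry nor definiteness is required. A conforming or nonconforming finite element method turns \eqref{pde} into
\begin{equation}\label{sys}
Ax=b,\qquad A\in\R^{n\times n}.
\end{equation}
The question studied here is whether \eqref{sys} can be solved in almost linear time \emph{from the matrix alone}.

This is the goal of algebraic multigrid; see the survey \cite{XZ} and the recent work \cite{KSW}. Its variants for elasticity and plates are supplied with near-null vectors \cite{VMB} or search for them adaptively \cite{aSA}, and no worst-case complexity bound seems to be available for such a search. The fast methods that are proved to work for rough coefficients use a spatial hierarchy of the unknowns. This applies to hierarchical matrices \cite{AFM,BH,FMP}, to operator-adapted wavelets and sparse Cholesky factors \cite{Owh,SSO}, and to the recovery of solution operators from matrix-vector products \cite{LLY,SO}.

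Algebraic solvers of nearly or almost linear complexity exist for diagonally dominant matrices and M-matrices \cite{AJSS,CKP,ST}. Boman, Hendrickson and Vavasis \cite{BHV} reduce scalar second-order diffusion problems to this case by means of the element data. Without those data, the method of Jambulapati et al.\ \cite{JLM} treats matrices that are spectrally equivalent to an unknown graph Laplacian in time $n^2$ up to logarithms. Some slightly larger combinatorial classes are already as hard as general linear systems \cite{KZ}. The extension of such guarantees to further discretized differential equations is among the open directions collected in \cite[Section 2.1]{Simons}. When only matrix-vector products and the condition number $\kappa$ are used, Krylov methods are optimal in the worst case: order $\sqrt\kappa$ products are needed for positive definite matrices and order $\kappa$ in general \cite{BHSW,DEM}.

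No earlier algorithm appears to be proved to solve \eqref{sys} in almost linear time without information beyond $A$. Such an algorithm is given below. The obstacle is that $A$ has no useful sign pattern, while the geometry that makes $A^{-1}$ compressible is hidden. The algorithm does not reconstruct this geometry. It exploits the quantity
\begin{equation}\label{Lambda}
\Lambda(K):=\sup_{t>0}\big\lVert \abs\big(t(K+tI)^{-1}\big)\big\rVert ,
\end{equation}
where $K$ is symmetric positive definite and $\abs$ is the entrywise absolute value. The results are the following:
\begin{itemize}
\item every symmetric $H$ with $\norm{\abs(H)}\le1$ is approximated to spectral error $\eps$ by a fast operator, computed from $(\eps^{-1}\log n)^{O(1)}$ products with $H$ (Theorem~\ref{compress}),
\item every symmetric positive definite system is solved with $(\Lambda(K)\log n)^{O(1)}\kappa^{o(1)}$ products per digit and $n$ times as many other operations (Theorem~\ref{solver}),
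\item for finite element matrices, $\Lambda(A^\top A)\lesssim(\log n)^{1+d/2}$, independently of the grading of the mesh and of the discrete inf-sup constant (Theorem~\ref{resolvent}),
\item consequently, \eqref{sys} is solved in $n\exp(O(\sqrt{\log n\log\log n}))$ operations per digit when $\kappa$ is polynomial in $n$; for second-order problems the result extends to dense Schur complements (Theorem~\ref{main}).
\end{itemize}
The spectral norm of an entrywise absolute value was used by Schild, Rao and Srivastava \cite{SRS} to quantify the localization of electrical flows. Matrices with small absolute row and column sums can be sparsified when their entries are accessible \cite{BKKS}. Earlier recovery from products concerns a prescribed sparsity pattern \cite{ACD,MR} or approximately sparse matrices \cite{PN}. Theorem~\ref{compress} also covers matrices in which every entry is tiny.

The paper is organized as follows. The algorithm and the class of discretizations are defined in Section 2. Section 3 proves the compression theorem and the resolvent bound. Convergence and complexity are derived in Section 4, and Section 5 contains examples. The parameters are listed in Appendix I in the order of their selection.

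Throughout, $|x|$ is the Euclidean norm, and $\norm{\cdot}$ and $\norm{\cdot}_F$ are the spectral and Frobenius norms. The symbol $\preceq$ denotes the Loewner order, whereas $\le$ between vectors or matrices is meant entrywise. The relation $X\lesssim Y$ stands for $X\le CY$, and $X\approx Y$ for the two-sided bound. The hidden constants are absolute in the algebraic statements. In the finite element statements they depend only on $d,m,M$, the shape regularity and the constants in (H1)--(H3) below. Arithmetic is exact; a real operation, a comparison and a draw of a uniform or Cauchy variable each count as one operation.

\section{Black-box algorithm}
This section fixes the algorithm and the hypotheses on the discretization.

Write $\norm{H}_{\rm abs}:=\norm{\abs(H)}$ and $H_t:=t(K+tI)^{-1}$. Two elementary facts are used repeatedly:
\begin{equation}\label{facts}
\norm H\le\norm H_{\rm abs}\le\norm H_F,\qquad\qquad \abs(X)\le Y\ \Longrightarrow\ \norm X\le\norm Y .
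\end{equation}
A computation has \emph{work} $w$ if it uses at most $w$ products with the given $n\times n$ matrix and at most $nw$ other operations. For symmetric $P$ and symmetric positive definite $N$, $k$ Richardson steps define the symmetric matrix
\[
\mathcal R_k(P,N):=\frac14\sum_{l=0}^{k-1}\Big(I-\frac14PN\Big)^lP .
\]
Since $N^{1/2}\mathcal R_kN^{1/2}=I-(I-\frac14N^{1/2}PN^{1/2})^k$, it follows for $c>0$ that
\begin{equation}\label{rich}
cN^{-1}\preceq P\preceq4N^{-1}\quad\Longrightarrow\quad(1-e^{-ck/4})N^{-1}\preceq\mathcal R_k(P,N)\preceq N^{-1}.
\end{equation}

\subsection{Algorithm}
The input consists of a routine $x\mapsto Kx$, a failure probability $0<\eta_0\le1/4$, and numbers $\kappa\ge16$ and $\Lambda\ge\Lambda(K)$. The matrix $K$ is symmetric with spectrum in $[1/\kappa,1]$. Set
\[
\theta:=\exp\sqrt{\log\kappa\,\log\log\kappa},\qquad J:=\Big\lceil\frac{\log\kappa}{\log\theta}\Big\rceil,\qquad t_j:=\theta^{-j},\qquad K_j:=K+t_jI .
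\]
Starting from $P_0:=I$, the loop
\[
\text{SOLVE}\ \rightarrow\ \text{COMPRESS}\ \rightarrow\ \text{UPDATE}
\]
converts a preconditioner $P_j$ for $K_j$ into one for $K_{j+1}$, for $j=0,\dots,J-1$. All operators are stored as routines.

The step SOLVE defines
\begin{equation}\label{solve}
Z_j:=\mathcal R_{k_1}(P_j,K_j),\qquad \widehat H_j:=t_{j+1}\mathcal R_{k_2}(P_j,K_{j+1}),
\end{equation}
with $k_1:=\lceil16\log(100\theta)\rceil$ and $k_2:=\lceil16\theta\log(200\theta\sqrt n)\rceil$.

The step COMPRESS takes a symmetric matrix $H$, a tolerance $\eps$ and a failure probability $\eta$, and returns an operator $\widetilde H$ that no longer calls $H$. It is run with fresh randomness on
\begin{equation}\label{call}
H=\widehat H_j/(2\Lambda),\qquad \eps=1/(400\,\theta\Lambda),\qquad\eta=\eta_0/J,
\end{equation}
and $\widetilde H_j:=2\Lambda\widetilde H$. Let $L:=\lceil\log_2(8n/(\eps\eta))\rceil$. The parameters $k,\delta,s$ below are fixed in Lemma~\ref{layer}.
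\begin{enumerate}
\item[(a)] Compute the positive weights $u\in\R^n$ of Lemma~\ref{weights}. For $\alpha=2^{-1},\dots,2^{-L}$ they define, only implicitly, the \emph{layers}
\[
B^\alpha_{ij}:=u_i\,\psi_\alpha(w_{ij})\,u_j,\qquad w_{ij}:=\frac{H_{ij}}{u_iu_j},\qquad \psi_\alpha(x):=\operatorname{sign}(x)\min\{(|x|-\alpha)_+,\alpha\}.
\]
\item[(b)] For each $\alpha$, put $p_i:=\min\{1,s\alpha u_i^2\}$. Draw $\Xi:=\diag(\xi_i/\sqrt{p_i})$ with independent Bernoulli variables $\xi_i$ of mean $p_i$, and draw an independent copy $\Xi'$.
\item[(c)] Recover sparse approximations $X$ of $B^\alpha\Xi$ and $Y$ of $B^\alpha\Xi'$ from products with $H$, as described in Lemma~\ref{layer}, and set
\begin{equation}\label{Btilde}
\widetilde B^\alpha:=\frac12\sum_{l=0}^{k-1}\Big(I-\frac12XX^\top\Big)^lX(\Xi'X)^\top Y^\top .
\end{equation}
\item[(d)] Return the symmetric part $\widetilde H$ of $\sum_\alpha\widetilde B^\alpha$.
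\end{enumerate}

The step UPDATE sets
\begin{equation}\label{update}
P_{j+1}:=Z_j+\theta t_j\,Z_j\widetilde H_jZ_j .
\end{equation}
The output is $P_J$.

\begin{remark}\rm
The expensive operator $\widehat H_j$ is called only while $\widetilde H_j$ is built. Afterwards $P_{j+1}$ calls $P_j$ just $O(\log\theta)$ times, although the shift has dropped by the factor $\theta$. This is the source of the gain over Krylov methods. Continuation in a shift is a known device \cite{JLM,LMP}, and a similar balance between depth and branching occurs in \cite{CKP}.
\end{remark}

\subsection{Discrete problems}
The objects in this subsection enter only the analysis. Scale $\Omega$ to diameter at most $1$. Let $\T$ be a shape-regular triangulation into closed simplices $T$ of diameter $h_T$, with $h_T\approx h_{T'}$ whenever $T$ and $T'$ touch. The patch $\omega_T$ is the union of the elements that touch $T$. For a union $\omega$ of elements, $\norm\cdot_\omega$ is the $L^2$ norm and $\norm\cdot_{m,\omega}$ is the broken $H^m$ norm.

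Let $V$ be a space of piecewise $H^m$ functions with values in $\R^M$ and basis $\varphi_1,\dots,\varphi_n$, $n\ge4$. Write $v=\sum_iv_i\varphi_i$ and $I(T):=\{i:\varphi_i|_T\ne0\}$. For a bilinear form $a$ on $V$, let $A_{ij}:=a(\varphi_j,\varphi_i)$.

\medskip\noindent
{\bf (H1)} (Local basis) Each $i$ has an element $T_i$ with $i\in I(T_i)$ and $\operatorname{supp}\varphi_i\subset\omega_{T_i}$. Moreover, $\#I(T)\lesssim1$, and there are numbers $\nu_T>0$, comparable on touching elements, with
\[
\sum_{i\in I(T)}v_i^2\approx\nu_T\norm v_T^2,\qquad \norm v_{m,T}\lesssim h_T^{-m}\norm v_T\qquad\text{for all }v\in V,\ T\in\T .
\]
{\bf (H2)} (Interpolation) There are a linear projection $\Pi$ from $L^2(\Omega;\R^M)$ onto $V$ and a linear map $E:V\to H^m_0(\Omega;\R^M)$ with
\begin{gather*}
\norm{\Pi w}_T\lesssim\norm w_{\omega_T}\quad(w\in L^2),\qquad \norm{\Pi w}_{m,T}\lesssim\norm w_{m,\omega_T}\quad(w\in H^m_0),\\
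\norm{Ev}_{m,T}+h_T^{-m}\norm{v-Ev}_T\lesssim\norm v_{m,\omega_T}\quad(v\in V).
\end{gather*}
{\bf (H3)} (Ellipticity) The form is a sum $a=\sum_Ta_T$ of bilinear forms with $|a_T(v,w)|\lesssim\norm v_{m,T}\norm w_{m,T}$. On a subspace $V_0\subset V$ of codimension $k_0$, it satisfies $a(v,v)\gtrsim\norm v_{m,\Omega}^2$.

\begin{remark}\label{garding}\rm
A G{\aa}rding inequality $\norm v_{m,\Omega}^2\lesssim a(v,v)+C\norm v_\Omega^2$ on $V$ gives the second part of (H3) with $k_0$ independent of the mesh. Indeed, for $0<\sigma<1$ require that $v=0$ on all elements with $h_T>\sigma$, and that $Ev$, extended by zero, has mean zero on the cubes of a grid of width $\sigma$. These are $O(\sigma^{-d})$ conditions. The Poincar\'e inequality and (H2) then give $\norm v_\Omega\lesssim\sigma\norm v_{m,\Omega}$, and a small fixed $\sigma$ suffices.
\end{remark}

The matrix $A$ is assumed to be nonsingular. The system matrix $\Sigma\in\R^{S\times S}$ is one of the following.

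\medskip\noindent
{\bf Case (A)}: $S=\{1,\dots,n\}$ and $\Sigma=A$, with any $m\ge1$.

\noindent
{\bf Case (B)}: $m=1$, $S$ is any nonempty index set for which $A_{S^cS^c}$ is nonsingular, and $\Sigma$ is the Schur complement $A_{SS}-A_{SS^c}A_{S^cS^c}^{-1}A_{S^cS}$.

\section{Auxiliary results}
The first half of this section analyzes COMPRESS. The second half, which is independent of the first, bounds $\Lambda(\Sigma^\top\Sigma)$.

Let $H$ be symmetric with $\norm H_{\rm abs}\le1$, and let $0<\eps,\eta\le1/2$. An event is called \emph{likely} if, for any prescribed absolute $c$, the absolute constants of the algorithm can be chosen so that it fails with probability at most $2^{-cL}$. Only $O(nL)$ such events occur below, and $n/\eta\le2^L$. Hence they all hold with probability at least $1-\eta$.

The first lemma uses the Cauchy sketch of Indyk \cite{Ind} to multiply approximately by $\abs(H)$.

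\begin{lemma}[Schur weights]\label{weights}
With work $O(L^2)$ one computes $u\in\R^n$ such that it is likely that
\begin{equation}\label{u}
u_i\ge1\ \text{ for all } i,\qquad |u|^2\le4n,\qquad\abs(H)u\le4u .
\end{equation}
\end{lemma}
\begin{proof}
Let $y\ge0$, and let $\zeta$ have independent standard Cauchy entries. Then $(H\diag(y)\zeta)_i$ is distributed as $(\abs(H)y)_i$ times a standard Cauchy variable. The modulus of the latter lies below $1/\sqrt2$ with probability less than $0.4$, and above $\sqrt2$ with the same probability. Let $y_i'$ be $\sqrt2$ times the median of the moduli in $O(L)$ independent trials. By Hoeffding's inequality, it is likely that
\[
\abs(H)y\le y'\le2\abs(H)y .
\]
Start from $y^0:=(1,\dots,1)^\top$ and put $y^{l+1}:=(y^l)'/4$. Then $|y^l|\le2^{-l}\sqrt n$, so $y^L\le y^0$. The vector $u:=\sum_{l<L}y^l$ has the first two properties in \eqref{u}, and $\abs(H)u\le4\sum_{l=1}^Ly^l\le4u$.
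\end{proof}

The next lemma is a standard hashing argument, compare \cite{CM}. The form needed here has a short proof.

\begin{lemma}[Sparse recovery]\label{hash}
Let $\sigma\ge1$ and $0<\delta\le1/2$. There is a random family of $O(\sigma\delta^{-1}L^2)$ vectors $f\in\{0,1\}^n$ with the following property. For each fixed $y\in\R^n$ with $\sum_j\min\{|y_j|,1\}\le\sigma$, a vector $\widetilde y$ with $O(\sigma\delta^{-1}L)$ nonzero entries is computed from the numbers $y\cdot f$ in $O(\sigma\delta^{-1}L^2)$ operations, and it is likely that $\max_j|y_j-\widetilde y_j|\le\delta$.
\end{lemma}
\begin{proof}
In one round, distribute the indices independently and uniformly among $\lceil16\sigma/\delta\rceil$ buckets. Measure the sum of $y$ over each bucket. For each binary digit, also measure the sums over the two parts of the bucket on which this digit of the index is $0$ and $1$.

Call the round good for $j$ if the other entries in the bucket of $j$ have moduli of sum at most $\delta/4$. Markov's inequality for the truncated moduli $\min\{|y_{j'}|,1\}$ shows that this has probability at least $3/4$. After $O(L)$ rounds it is likely that, for every $j$, more than half of the rounds are good. The median of the sums over the buckets containing $j$ is then within $\delta/4$ of $y_j$.

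Each bucket proposes one index, by choosing for every digit the part whose sum has the larger modulus. If $|y_j|>\delta$, then $j$ is proposed in each round that is good for it. Let $\widetilde y_j$ be the median for the proposed indices and zero for all others.
\end{proof}

\begin{lemma}[Row sampling]\label{sample}
Let $G$ have $n$ rows $g_i^\top$ and at most $2n$ columns, with $\norm G\le2$ and $|g_i|^2\le16\alpha u_i^2$. Let $\Xi$ be drawn as in step {\rm(b)}, independently of $G$. If $0<\delta\le1/2$ and $s\ge C\delta^{-2}L$, then it is likely that $\norm{G^\top\Xi^2G-G^\top G}\le\delta$.
\end{lemma}
\begin{proof}
The matrix Bernstein inequality \cite[Theorem 1.4]{Tro} states that independent, centered, symmetric $N\times N$ matrices $F_i$ with $\norm{F_i}\le R$ and $\norm{\sum_i\mathbb EF_i^2}\le v$ satisfy
\[
\mathbb P\Big(\Big\lVert\sum_iF_i\Big\rVert\ge\delta\Big)\le2N\exp\Big(-\frac{\delta^2}{2v+2R\delta/3}\Big).
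\]
Take $F_i=(\xi_i/p_i-1)g_ig_i^\top$. It vanishes if $p_i=1$, and otherwise $|g_i|^2/p_i\le16/s$. Hence $R=16/s$ and $v=16\norm G^2/s\le64/s$ are admissible.
\end{proof}

The entries of $H$ may all be too small to be detected. After the columns are sampled at the rate belonging to one layer, however, the surviving entries of that layer stand out in their rows. The layer is then rebuilt from sampled rows and columns, in the spirit of \cite{FKV}.

\begin{lemma}[Approximation of one layer]\label{layer}
Let $\eps_1:=\eps/(2L)$, $k:=\lceil4\eps_1^{-2}\rceil$, $\delta:=c\,\eps_1^5$ and $s:=C\delta^{-2}L$, with absolute constants $c$ small and $C$ large. Suppose \eqref{u} holds. Then matrices $X,Y$ with $(L/\eps)^{O(1)}$ nonzero entries per row are computed with work $(L/\eps)^{O(1)}$, such that it is likely that $\norm{\widetilde B^\alpha-B^\alpha}\le\eps_1$.
\end{lemma}
\begin{proof}
Write $B:=B^\alpha$ and $D_{ij}:=u_i\min\{|w_{ij}|,\alpha\}u_j$. Both matrices are symmetric and $\abs(B)\le D\le\abs(H)$, so $\norm B,\norm D\le1$. By \eqref{u},
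\begin{equation}\label{rows}
\sum_j|w_{ij}|u_j^2\le4,\qquad\text{and hence}\qquad\sum_jD_{ij}^2\le4\alpha u_i^2 .
\end{equation}

\emph{Step 1 (sampling).} For each $i$, the sum
\[
\sigma_i:=\sum_j\xi_j\min\{|w_{ij}|/\alpha,1\}
\]
has independent terms in $[0,1]$ and mean at most $4s$. By Chernoff's inequality it is likely that $\sigma_i\le8s$. Separation of the columns with $p_j=1$ from the others then gives
\begin{equation}\label{rows2}
\sum_j(D\Xi)_{ij}^2\le4\alpha u_i^2+\frac{\alpha u_i^2}{s}\,\sigma_i\le12\alpha u_i^2 .
\end{equation}
Lemma~\ref{sample} for $G=B$ and $G=D$ shows
\begin{equation}\label{s1}
\norm{B\Xi^2B-B^2}\le\delta,\qquad\norm{B\Xi}^2\le\norm{D\Xi}^2\le2 .
\end{equation}
Now fix $\Xi$. By \eqref{rows}--\eqref{s1}, the block matrices $[B\Xi,\ B]$ and $[D\Xi,\ D]$ have norm at most $\sqrt3$ and satisfy the hypotheses of Lemma~\ref{sample}. That lemma, applied with $\Xi'$, yields
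\begin{equation}\label{s2}
\norm{(\Xi'B\Xi)^\top\Xi'B-(B\Xi)^\top B}\le\delta,\qquad\norm{\Xi'D\Xi}\le2,\qquad\norm{D\Xi'}\le2 .
\end{equation}

\emph{Step 2 (recovery).} Apply Lemma~\ref{hash} with $\sigma=8s$ and one common family of test vectors to the $n$ vectors $y^{(i)}:=(\xi_jw_{ij}/\alpha)_j$. Since
\[
y^{(i)}\cdot f=\frac{1}{\alpha u_i}\big(H\diag(\xi_j/u_j)f\big)_i ,
\]
one product with $H$ supplies a measurement for all rows at once. This gives numbers $\widetilde w_{ij}$ with $|\widetilde w_{ij}-w_{ij}|\le\delta\alpha$ whenever $\xi_j=1$. Define
\[
X_{ij}:=u_i\,\psi_\alpha(\widetilde w_{ij})\,u_j\,\xi_j/\sqrt{p_j},
\]
and define $Y$ in the same way from $\Xi'$. The bounds on work and sparsity follow from Lemma~\ref{hash}.

If $|w_{ij}|\le\alpha/2$, then $\psi_\alpha(\widetilde w_{ij})=\psi_\alpha(w_{ij})=0$. Otherwise the two values differ by at most $\delta\alpha\le2\delta\min\{|w_{ij}|,\alpha\}$, because $\psi_\alpha$ is $1$-Lipschitz. Therefore $\abs(X-B\Xi)\le2\delta D\Xi$ and $\abs(Y-B\Xi')\le2\delta D\Xi'$. Together with \eqref{facts}, \eqref{s1} and \eqref{s2}, this proves
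\[
\norm{X-B\Xi}+\norm{\Xi'X-\Xi'B\Xi}+\norm{Y-B\Xi'}\le12\delta .
\]
All matrices here have bounded norm. Hence \eqref{s1} and \eqref{s2} lead to
\begin{equation}\label{cube}
\norm{XX^\top-B^2}+\norm{X(\Xi'X)^\top Y^\top-B^3}\lesssim\delta .
\end{equation}

\emph{Step 3 (from $B^2$ and $B^3$ to $B$).} For $|x|\le1$,
\[
\Big|x-\frac12\sum_{l=0}^{k-1}\Big(1-\frac{x^2}2\Big)^lx^3\Big|=|x|\Big(1-\frac{x^2}2\Big)^k\le k^{-1/2}\le\frac{\eps_1}2 .
\]
For small $c$, both $I-\frac12XX^\top$ and $I-\frac12B^2$ are contractions, so their $l$th powers differ by $O(l\delta)$. Thus \eqref{Btilde} and \eqref{cube} give $\norm{\widetilde B^\alpha-B}\le\eps_1/2+O(k^2\delta)\le\eps_1$.
\end{proof}

\begin{theorem}[Compression from products]\label{compress}
Let $H$ be symmetric with $\norm H_{\rm abs}\le1$. With work $(L/\eps)^{O(1)}$, {\rm COMPRESS} returns a symmetric $\widetilde H$ that is applied to a vector in $n(L/\eps)^{O(1)}$ operations and without products with $H$. With probability at least $1-\eta$, it satisfies $\norm{H-\widetilde H}\le\eps$.
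\end{theorem}
\begin{proof}
By \eqref{u}, $|w_{ij}|\le1$. For $|x|\le1$, the sum $\sum_\alpha\psi_\alpha(x)$ equals $\operatorname{sign}(x)(|x|-2^{-L})_+$. Hence $\abs(H-\sum_\alpha B^\alpha)\le2^{-L}uu^\top$, and the right-hand side has norm at most $2^{-L}4n\le\eps/2$. Lemma~\ref{layer} adds the error $L\eps_1=\eps/2$. Symmetrization does not increase the error.
\end{proof}

The remainder of this section assumes (H1)--(H3) and Case (A) or (B). Fix $\tau>0$ and let now
\[
H:=\tau^2(\Sigma^\top\Sigma+\tau^2I)^{-1}.
\]
This matrix is first expressed through a local variational problem. Given $g\in\R^S$, put $x:=Hg$ and $y:=-\Sigma x/\tau$, so that $\tau x-\Sigma^\top y=\tau g$. Extend $x$ and $y$ to coefficient vectors of $v,w\in V$ such that $Av$ and $A^\top w$ vanish outside $S$. With $\langle v,v'\rangle:=\sum_{i\in S}v_iv_i'$,
\[
\tau\langle v,\phi\rangle-a(\phi,w)=\tau\langle g,\phi\rangle,\qquad a(v,\phi)+\tau\langle w,\phi\rangle=0\qquad\text{for all }\phi\in V.
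\]
For arbitrary pairs $U=(v,w)$ and $U'=(v',w')$ in $V^2$, define
\[
c(U,U'):=\tau\langle v,v'-w'\rangle-a(v'-w',w)+a(v,v'+w')+\tau\langle w,v'+w'\rangle .
\]
The pair $U_g$ constructed above depends linearly on $g$ and satisfies
\begin{equation}\label{var}
c(U_g,U')=\tau\langle g,v'-w'\rangle\qquad\text{for all }U'\in V^2 .
\end{equation}
With $U_i:=(v_i,w_i)$, introduce the energies
\[
e_T(U):=\norm U_{m,T}^2+\tau\sum_{i\in S,\ T_i=T}|U_i|^2,\qquad e(U):=\sum_{T\in\T}e_T(U).
\]
By (H1), $e_T(U)=0$ if $U$ vanishes on $T$. The mixed terms in $c(U,U)$ cancel, which leaves $a(v,v)+a(w,w)+\tau\langle v,v\rangle+\tau\langle w,w\rangle$. Thus (H3) gives a splitting $c=\sum_Tc_T$ with
\begin{equation}\label{coer}
|c_T(U,U')|\lesssim e_T(U)^{1/2}e_T(U')^{1/2},\qquad\qquad e(U)\lesssim c(U,U)\quad\text{for }U\in V_0^2,
\end{equation}
uniformly in $\tau$. Choose distinct points $z_i\in T_i$. Fix a center $z$, let $B_r$ be the closed ball of radius $r$ about $z$, and let $e(U;r)$ be the sum of $e_T(U)$ over the elements that meet $B_r$.

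The next two lemmas follow the pattern of Bebendorf and Hackbusch \cite{BH}; discrete versions appear in \cite{AFM,FMP}. The points needed here are the uniformity in $\tau$ and in the grading.

\begin{lemma}[Discrete Caccioppoli inequality]\label{cacc}
There is $0<\rho<1$, depending only on the data allowed in $\lesssim$, with the following property. Let $0<R\le3$ and $R\le r<r+\delta\le2R$. Then $V^2$ has a subspace $\mathcal U$ of codimension $\lesssim k_0+(R/\delta)^d$ such that
\[
e(U;r)\le\rho\,e(U;r+\delta)
\]
holds for every $U\in\mathcal U$ that satisfies
\begin{equation}\label{harm}
c(U,U')=0\quad\text{for all }U'\in V^2\text{ with }U_i'=0\text{ whenever }|z_i-z|\ge r+\delta .
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1 (the subspace).} Let $c_0>0$ be small, depending only on $d$ and the shape regularity. Call $T$ \emph{large} if $h_T>c_0\delta$ and $\omega_T$ meets $B_{2R}$. A large element touches an element of comparable size that meets $B_{2R}$, and the latter occupies a volume $\gtrsim\delta^d$ in $B_{3R}$. Hence there are $\lesssim(R/\delta)^d$ large elements.

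Choose a smooth $0\le\chi\le1$ with $\chi=1$ on $B_{r+2\delta/5}$, $\chi=0$ outside $B_{r+3\delta/5}$, and $|D^j\chi|\lesssim\delta^{-j}$ for $j\le m$. Define
\[
W:=\Pi(\chi U)\quad\text{in Case (A)},\qquad W:=\sum_i\chi(z_i)U_i\varphi_i\quad\text{in Case (B)}.
\]
The space $\mathcal U$ consists of all $U$ such that
\begin{enumerate}
\item[(i)] $U=0$ on $\omega_T$ for every large $T$,
\item[(ii)] $EU$, extended by zero, is orthogonal to the polynomials of degree less than $m$ on each cube that belongs to a fixed grid of width $c_0\delta$ and meets $B_{2R}$,
\item[(iii)] $W\in V_0^2$.
\end{enumerate}
These are $\lesssim k_0+(R/\delta)^d$ linear conditions.

\emph{Step 2 (testing).} On an element $T$, one has $W=U$ if $\chi=1$ on $\omega_T$, $W=0$ if $\chi=0$ on $\omega_T$, and $W=U=0$ if $T$ is large. In Case (A) this follows from the first bound in (H2). In Case (B) it follows from (H1), since $z_i\in\omega_T$ for $i\in I(T)$.

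An element that is not large has $h_T\le c_0\delta$ or a patch outside $B_{2R}$. Consequently $W=U$ on all elements that meet $B_r$. Likewise, if $|z_i-z|\ge r+\delta$, then $W=0$ on $T_i$ and so $W_i=0$. Hence \eqref{harm} gives $c(U,W)=0$. Let $\mathcal S$ be the set of elements that are not large and whose patch meets both $\{\chi\ne0\}$ and $\{\chi\ne1\}$. On every other element, $W$ or $W-U$ vanishes. Therefore \eqref{coer} and (iii) imply
\begin{equation}\label{test}
e(U;r)\le e(W)\lesssim c(W,W)=c(W-U,W)\lesssim\sum_{T\in\mathcal S}\big(e_T(U)+e_T(W)\big).
\end{equation}

\emph{Step 3 (the transition zone).} Put $\Gamma:=e(U;r+\delta)-e(U;r)$ and $\mathcal A:=B_{r+4\delta/5}\setminus B_{r+\delta/5}$. If $T$ meets $\mathcal A$, then either $U=0$ on $\omega_T$ by (i), or $\omega_T\subset B_{r+\delta}\setminus B_r$. The finite overlap of the patches shows
\begin{equation}\label{gap}
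\sum_{T\cap\mathcal A\ne\emptyset}\ \sum_{T'\subset\omega_T}e_{T'}(U)\lesssim\Gamma .
\end{equation}
For $T\in\mathcal S$, the patch $\omega_T$ and all grid cubes that meet it lie in $\mathcal A$. The Poincar\'e inequality on these cubes, (ii), (H2) and \eqref{gap} give
\begin{equation}\label{poin}
\sum_{T\in\mathcal S}\Big(\sum_{j=0}^m\delta^{2(j-m)}\norm{D^jEU}_{\omega_T}^2+h_T^{-2m}\norm{U-EU}_{\omega_T}^2\Big)\lesssim\Gamma .
\end{equation}

In Case (A), split $\chi U=\chi EU+\chi(U-EU)$. Then (H1) and (H2) yield
\[
\norm W_{m,T}\lesssim\norm{\chi EU}_{m,\omega_T}+h_T^{-m}\norm{U-EU}_{\omega_T},\qquad
\sum_{T_i=T}|W_i|^2\lesssim\sum_{T'\subset\omega_T}\sum_{i\in I(T')}|U_i|^2 .
\]
After summation over $\mathcal S$, the squares of the first quantities are $\lesssim\Gamma$ by the Leibniz rule, $\delta\le3$ and \eqref{poin}. The second quantities, multiplied by $\tau$, sum to $\lesssim\Gamma$ by \eqref{gap}, because $S$ contains every index.

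In Case (B), $|W_i|\le|U_i|$. Fix a point $z_T\in T$. For $i\in I(T)$, the $i$th coefficient of $W-\chi(z_T)U$ is $\lesssim(h_T/\delta)|U_i|$. Hence (H1) and $h_T\le\delta$ show
\[
\norm W_{1,T}\lesssim\norm U_{1,T}+\delta^{-1}\norm U_T\le\norm U_{1,T}+\delta^{-1}\norm{EU}_T+h_T^{-1}\norm{U-EU}_T ,
\]
and \eqref{gap}--\eqref{poin} apply again.

In both cases \eqref{test} becomes $e(U;r)\le C_1\Gamma$. This is the assertion with $\rho=C_1/(1+C_1)$.
\end{proof}

\begin{lemma}[Separated blocks]\label{far}
Let $0<R\le3$, let $q\ge1$, and define
\[
\mathcal I:=\{i\in S:|z_i-z|\le R\},\qquad\mathcal O:=\{i\in S:|z_i-z|\ge(1+1/q)R\}.
\]
Then $\norm{H_{\mathcal I\mathcal O}}_F^2\lesssim k_0+q^d$.
\end{lemma}
\begin{proof}
Let $l\ge1$ be an integer and $\delta:=R/(ql)$. If $g$ is supported in $\mathcal O$, then \eqref{var} shows that $U_g$ satisfies \eqref{harm} for $r=R,R+\delta,\dots,R+(l-1)\delta$. Require that $U_g$ lies in $V_0^2$ and in the $l$ corresponding spaces of Lemma~\ref{cacc}. This imposes at most $N_l:=Cl^{d+1}(k_0+q^d)$ linear conditions on $g$. For such $g$, \eqref{var} and \eqref{coer} give $e(U_g)\lesssim\tau^{1/2}|g|\,e(U_g)^{1/2}$. Therefore
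\[
\tau|H_{\mathcal I\mathcal O}\,g|^2\le e(U_g;R)\le\rho^le(U_g)\lesssim\rho^l\tau|g|^2 .
\]
By the min-max principle, the singular values of $H_{\mathcal I\mathcal O}$ satisfy $s_j^2\lesssim\rho^l$ for $j>N_l$. They are also at most $1$. Hence $\sum_js_j^2\lesssim N_1+\sum_{l\ge1}N_{l+1}\rho^l\lesssim k_0+q^d$.
\end{proof}

\begin{theorem}[Absolute resolvent bound]\label{resolvent}
Under {\rm(H1)--(H3)}, in Cases {\rm(A)} and {\rm(B)},
\[
\Lambda(\Sigma^\top\Sigma)\lesssim(k_0+\log^dn)^{1/2}\log n .
\]
\end{theorem}
\begin{proof}
Let $q:=\lceil\log n\rceil$, and let $F\lesssim(k_0+q^d)^{1/2}$ bound the Frobenius norms in Lemma~\ref{far}. Denote by $\lambda(N)$ the maximum of $\norm{H_{\mathcal X\mathcal X}}_{\rm abs}$ over all $\mathcal X\subset S$ with $\#\mathcal X\le N$. With $N_0:=2\cdot13^d$, one has $\lambda(N_0)\le N_0^{1/2}$.

Suppose $N:=\#\mathcal X>N_0$, and identify each index with its point $z_i$. The set is split by a ring separator, as in \cite{HM}. Among the closed balls centered in $\mathcal X$ that contain at least $N/N_0$ of its points, choose one of least radius $R$, with center $z$. Then $0<R\le1$. A maximal $R/2$-separated subset of $\mathcal X\cap B_{3R}$ has at most $13^d$ points, and the balls of radius $R/2$ about them cover $\mathcal X\cap B_{3R}$. The minimality of $R$ implies $\#(\mathcal X\cap B_{3R})\le N/2$.

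Let $x\ge0$ be a unit vector on $\mathcal X$ with $x^\top\abs(H_{\mathcal X\mathcal X})x=\norm{H_{\mathcal X\mathcal X}}_{\rm abs}$. The radii $R_j:=(1+1/q)^jR$, $0\le j\le q$, lie in $[R,3R]$. One of the $q$ rings $\mathcal Y:=\{i\in\mathcal X:R_j<|z_i-z|<R_{j+1}\}$ has $|x_{\mathcal Y}|^2\le1/q$. Let $\mathcal I$ and $\mathcal O$ be the parts of $\mathcal X$ inside and outside this ring. Both $\mathcal I\cup\mathcal Y$ and $\mathcal O\cup\mathcal Y$ have at most $N':=(1-1/N_0)N$ points. Since all terms of the quadratic form are nonnegative,
\[
\norm{H_{\mathcal X\mathcal X}}_{\rm abs}\le\lambda(N')\big(|x_{\mathcal I\cup\mathcal Y}|^2+|x_{\mathcal O\cup\mathcal Y}|^2\big)+2F|x_{\mathcal I}||x_{\mathcal O}|\le(1+1/q)\lambda(N')+F .
\]
This recursion ends after $O(\log n)$ steps, and $(1+1/q)^{O(\log n)}\lesssim1$. Hence $\norm H_{\rm abs}\lesssim1+F\log n$ for every $\tau>0$.
\end{proof}

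\section{Convergence analysis}
The two halves of Section 3 are now combined.

\subsection{Uniform spectral equivalence}
The errors made on one level do not accumulate on the next.

\begin{theorem}[Spectral equivalence]\label{equiv}
With probability at least $1-\eta_0$, the algorithm of Subsection 2.1 produces symmetric operators with
\begin{equation}\label{inv}
\tfrac14K_j^{-1}\preceq P_j\preceq4K_j^{-1}\qquad\text{for } j=0,\dots,J .
\end{equation}
\end{theorem}
\begin{proof}
The case $j=0$ follows from $I\preceq K_0\preceq2I$. Assume \eqref{inv} on level $j$. Abbreviate $t:=t_j$, $t':=t/\theta$, $G:=K_j^{-1}$, $N:=K_{j+1}$ and $\epsilon:=1/(100\theta)$.

\emph{Step 1 (accuracy of the ingredients).} Since $\theta^{-1}N^{-1}\preceq G\preceq N^{-1}$, implication \eqref{rich} applies to the two operators in \eqref{solve} with $c=1/4$ and $c=1/(4\theta)$. It gives
\[
Z_j=G^{1/2}(I+\Delta)G^{1/2}\ \text{ with }\ -\epsilon I\preceq\Delta\preceq0,\qquad\norm{\widehat H_j-H_{t'}}\le\frac{\epsilon}{2\sqrt n}.
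\]
By \eqref{facts}, $\norm{\widehat H_j}_{\rm abs}\le\Lambda+\epsilon/2\le2\Lambda$. Theorem~\ref{compress} therefore applies to \eqref{call}. With conditional probability at least $1-\eta_0/J$,
\[
\norm{\widetilde H_j-H_{t'}}\le\epsilon .
\]

\emph{Step 2 (the update).} Let $Q:=tN^{1/2}Z_jN^{-1/2}$. Since $\theta tH_{t'}=t^2N^{-1}$, definition \eqref{update} reads
\begin{equation}\label{three}
N^{1/2}P_{j+1}N^{1/2}=N^{1/2}Z_jN^{1/2}+QQ^\top+\theta t\,N^{1/2}Z_j(\widetilde H_j-H_{t'})Z_jN^{1/2}.
\end{equation}
The matrices $G$ and $N$ commute, and
\[
\norm{N^{1/2}G^{1/2}}\le1,\qquad\norm G\le1/t,\qquad\norm{N^{-1}}\le1/t'.
\]
Hence the first term of \eqref{three} differs from $NG$ by at most $\epsilon\le0.01$. Next,
\[
\norm{Q-tG}=t\norm{N^{1/2}G^{1/2}\Delta G^{1/2}N^{-1/2}}\le\epsilon\sqrt\theta\le0.01,
\]
so the second term differs from $t^2G^2$ by at most $0.03$. Finally, $\norm{N^{1/2}Z_j}^2\le1/t$ bounds the third term by $\theta\epsilon=0.01$.

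An eigenvalue $\lambda$ of $K$ corresponds to the eigenvalue
\[
\frac{\lambda+t'}{\lambda+t}+x^2\in[\,1-x+x^2,\ 2\,]\subset[3/4,2],\qquad x:=\frac t{\lambda+t},
\]
of $NG+t^2G^2$. The spectrum of \eqref{three} thus lies in $[0.7,2.05]$, which implies \eqref{inv} on level $j+1$. A union bound over the levels finishes the proof.
\end{proof}

\subsection{Almost linear complexity}
The first result holds for any symmetric positive definite matrix, sparse or dense.

\begin{theorem}[Complexity in terms of $\Lambda$]\label{solver}
There is an absolute constant $C$ with the following property. Let $K$ be symmetric with spectrum in $[1/\kappa,1]$, where $\kappa\ge16$, and let $\Lambda\ge\Lambda(K)$. The construction of $P_J$ and each application of $P_J$ have work at most
\[
w:=\big(\Lambda\log(n/\eta_0)\big)^C\exp\big(C\sqrt{\log\kappa\,\log\log\kappa}\big).
\]
With probability at least $1-\eta_0$, one has $\frac18K^{-1}\preceq P_J\preceq4K^{-1}$. In that event, for every $b$ and $0<\eps\le1/2$, work $O(w\log(1/\eps))$ produces $x$ with
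\[
|K^{1/2}(x-K^{-1}b)|\le\eps\,|K^{-1/2}b| .
\]
\end{theorem}
\begin{proof}
The bound $t_J\le1/\kappa$ gives $K\preceq K_J\preceq2K$, so the spectral estimate follows from Theorem~\ref{equiv}. By \eqref{rich}, the vector $x:=\mathcal R_k(P_J,K)b$ with $k=\lceil32\log(1/\eps)\rceil$ has the asserted accuracy.

Note that $J\lesssim\log\theta$ and $\log\log\kappa\le\log\theta\le\log\kappa$. By Theorem~\ref{compress} and \eqref{call}, there is $w_*=(\theta\Lambda\log(n/\eta_0))^{O(1)}$ such that COMPRESS uses at most $w_*$ products with $\widehat H_j$ and $nw_*$ other operations, and $\widetilde H_j$ is applied in $nw_*$ operations. Let $w_j\ge1$ bound the work of one application of $P_j$. Formula \eqref{update} requires two applications of $Z_j$ and one of $\widetilde H_j$. Hence one may take
\[
w_0=1,\qquad w_{j+1}=(C_2\log\theta)\,w_j+w_*
\]
with an absolute constant $C_2\ge2$. Since $J\log\log\kappa\lesssim\log\theta$, this gives
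\[
w_J\lesssim w_*(C_2\log\theta)^J\le w_*\theta^{O(1)}.
\]
A product with $\widehat H_j$ has work $O(k_2w_j)$. The whole construction therefore has work $O(Jw_*k_2w_J)$, which is $(\theta\Lambda\log(n/\eta_0))^{O(1)}$.
\end{proof}

\begin{theorem}[Black-box solution of elliptic systems]\label{main}
Assume {\rm(H1)--(H3)} and Case {\rm(A)} or {\rm(B)}. Let numbers $0<\sigma_-\le\sigma_+$ that enclose the singular values of $\Sigma$ be given, and put $\kappa:=\max\{16,n,(\sigma_+/\sigma_-)^2\}$. For $b\in\R^S$ and $0<\eps\le1/2$, the algorithm finds, with probability at least $1-1/n$, a vector $x$ with $|\Sigma x-b|\le\eps|b|$. It uses
\[
\lesssim(1+k_0)^C\exp\big(C\sqrt{\log\kappa\,\log\log\kappa}\big)\log(1/\eps)
\]
products with $\Sigma$ and $\Sigma^\top$, and $\#S$ times as many other operations, where $C$ is absolute. No other information on the problem is used. In particular, if $k_0\lesssim1$ and $\kappa\le n^{O(1)}$, then \eqref{sys} is solved in
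\[
n\exp\big(O(\sqrt{\log n\,\log\log n})\big)\log(1/\eps)=n^{1+o(1)}\log(1/\eps)
\]
operations.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{solver} with $\eta_0=1/n$ to $K:=\Sigma^\top\Sigma/\sigma_+^2$ and the right-hand side $\Sigma^\top b/\sigma_+^2$. Its error bound is exactly $|\Sigma x-b|\le\eps|b|$.

The value of $\Lambda(K)$ need not be known. Run the algorithm with $\Lambda=1,2,4,\dots$ and stop as soon as the residual meets the tolerance. The work bounds hold for every trial value, and the first trial with $\Lambda\ge\Lambda(K)$ succeeds with probability at least $1-1/n$. The bounds for the earlier trials form a geometric series.

The quantity \eqref{Lambda} is invariant under scaling of $K$, so Theorem~\ref{resolvent} bounds it. Powers of $\log n\le\log\kappa$ are absorbed by the exponential factor. Finally, (H1) and (H3) show that $A$ has $O(n)$ nonzero entries, so a product with $A$ or $A^\top$ costs $O(n)$ operations.
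\end{proof}

\begin{remark}\rm
Let $\beta$ be the discrete inf-sup constant of $a$ in the norm $\norm\cdot_{m,\Omega}$. Then (H1) and (H3) give
\[
\norm A\,\norm{A^{-1}}\lesssim\beta^{-1}\big(\min_Th_T\big)^{-2m}\,\max_T\nu_T\big/\min_T\nu_T .
\]
Thus the condition number is polynomial in $n$ whenever these three factors are. The numbers $\sigma_\pm$ need to be known only up to polynomial factors. No smallness of the mesh-size is assumed, and $\beta$ may tend to zero polynomially.
\end{remark}

\begin{remark}\rm
A power of $\Lambda$ in Theorem~\ref{solver} cannot be avoided. Every $K$ has $\Lambda(K)\le\sqrt n$ by \eqref{facts}, while polynomially conditioned positive definite systems require $n^{1-o(1)}$ products in the worst case \cite{BHSW}.
\end{remark}

\section{Examples}
This section lists some problems to which the one algorithm applies without modification.

\begin{example}[Elasticity, plates and general second-order equations]\rm
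On Lipschitz polyhedra, (H1) and (H2) are standard for Lagrange elements of fixed degree and Crouzeix--Raviart elements ($m=1$), and for the planar Argyris and Morley elements ($m=2$). Derivative degrees of freedom are scaled by the local mesh-size, which gives $\nu_T=h_T^{-d}$. The map $\Pi$ is the elementwise $L^2$ projection followed by averaging of the degrees of freedom, with those fixed by the boundary condition set to zero; compare \cite{EG}. The map $E$ is the identity for conforming elements and an enriching operator \cite{Bre} otherwise.

By Remark~\ref{garding}, Theorem~\ref{main} covers scalar second-order equations with bounded convection and reaction of either sign, conforming linear elasticity, and clamped Kirchhoff plates. The coercivity in (H3) is only global, so Korn's first inequality suffices for elasticity.
\end{example}

\begin{example}[Raviart--Thomas method]\rm
Consider $-\operatorname{div}(\mathbf A\nabla u+u\mathbf b)+\gamma u=f$ in the plane with piecewise constant data and symmetric, uniformly positive definite $\mathbf A$. The representation formula of Marini \cite{Mar}, in its extension to this equation \cite{CDNP}, \cite[Section 3]{DNP}, removes the saddle point structure of the lowest-order mixed method. Let $x_T$ be the centroid of $T$, let $\overline v$ denote elementwise means, and assume $|s_T\gamma|\le1/2$, where
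\[
s_T:=\frac1{4|T|}\int_T(x-x_T)\cdot\mathbf A^{-1}(x-x_T)\,dx .
\]
Let the Crouzeix--Raviart function $v$, with $u_h:=(\overline v+s_Tf)/(1+s_T\gamma)$ on $T$, solve
\begin{equation}\label{cr}
\sum_{T\in\T}\int_T(\mathbf A\nabla v+u_h\mathbf b)\cdot\nabla\phi\,dx+(\gamma u_h,\phi)=(f,\phi)\qquad\text{for all }\phi\in V .
\end{equation}
Then $u_h$ and $\mathbf p_h:=-(\mathbf A\nabla v+u_h\mathbf b)+\frac12(f-\gamma u_h)(x-x_T)$ form the mixed solution. The bilinear form in \eqref{cr} is the broken diffusion form plus bounded local terms of lower order, so it satisfies (H3). If its matrix is nonsingular and polynomially conditioned, the mixed solution is therefore obtained in $n^{1+o(1)}$ operations per digit.
\end{example}

\begin{example}[Interface operators]\rm
In substructuring, $S$ is the set of interface unknowns of a second-order problem. The matrix $\Sigma$ is not assembled, and each product requires a round of subdomain solves. If $a$ is coercive and $A$ is polynomially conditioned, then so is $\Sigma$. Case (B) shows that $n^{o(1)}$ rounds per digit suffice, whatever the shape of the interface.
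\end{example}

\begin{example}[Weak maximum principles]\rm
Suppose that for each $t>0$ some positive diagonal matrix $D$ satisfies $\norm{D^{-1}H_tD}_{\ell^\infty\to\ell^\infty}\le\Lambda$. The spectral radius of the symmetric matrix $\abs(H_t)$ is then at most $\Lambda$, so $\Lambda(K)\le\Lambda$. This holds with $\Lambda=1$ and $D=I$ for positive definite diagonally dominant matrices. Theorem~\ref{solver} thus extends almost linear solvability from this class to all sparse, polynomially conditioned, positive definite matrices whose resolvents obey a maximum principle up to a factor $n^{o(1)}$.
\end{example}

\subsection*{Observations}
The scope of the results is limited in three respects.
\begin{itemize}
\item The bound is $n^{1+o(1)}$ and not $O(n)$. The exponents in COMPRESS are large, rounding errors are not analyzed, and no practical efficiency is claimed.
\item The constants in Theorem~\ref{resolvent} depend on the coefficient bounds and on the shape regularity. Unbounded contrast, wave number or P\'eclet number is not covered.
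\item Saddle point matrices are covered only after a reduction to the form (H3), such as \eqref{cr}.
\end{itemize}

\section{Conclusions}
Polynomially conditioned finite element equations of linear elliptic systems can be solved in almost linear time from the matrix alone. The algorithm needs only a bound on the entrywise absolute values of the resolvents. For finite element matrices this bound is polylogarithmic for every order and dimension, also in the non-symmetric and indefinite case. Whether the factor $n^{o(1)}$ can be reduced to a power of $\log n$ under the same hypothesis remains open.

\begin{center}
{\bf Appendix I}\\
Parameters in the order of their selection\\[4pt]
{\small
\begin{tabular}{|c|l|l|}
\hline
Parameter & Value or dependence & First use\\ \hline
$c_0$ & $d$ and shape regularity & Lemma~\ref{cacc}\\
$\rho$ & $C_1/(1+C_1)$, from $c_0$ and (H1)--(H3) & Lemma~\ref{cacc}\\
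$q$ & $\lceil\log n\rceil$ & Theorem~\ref{resolvent}\\ \hline
$\theta,\ J$ & $\exp\sqrt{\log\kappa\log\log\kappa}$,\quad $\lceil\log\kappa/\log\theta\rceil$ & Subsection 2.1\\
$k_1,\ k_2$ & $\lceil16\log(100\theta)\rceil$,\quad $\lceil16\theta\log(200\theta\sqrt n)\rceil$ & SOLVE\\
$\eps,\ \eta$ & $1/(400\theta\Lambda)$,\quad $\eta_0/J$ & COMPRESS\\
$L$ & $\lceil\log_2(8n/(\eps\eta))\rceil$ & COMPRESS\\
$\eps_1,\ k$ & $\eps/(2L)$,\quad $\lceil4\eps_1^{-2}\rceil$ & Lemma~\ref{layer}\\
$\delta,\ s$ & $c\,\eps_1^5$,\quad $C\delta^{-2}L$ & Lemma~\ref{layer}\\ \hline
\end{tabular}}
\end{center}

\end{document}
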